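\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newtheorem{alphtheorem}{Theorem}
\newtheorem{alphcorollary}[alphtheorem]{Corollary}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Prod}{Prod}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\let\epsilon\varepsilon

\title[Curves and products in positive characteristic]{On the degree of curves on varieties of maximal Albanese dimension in positive characteristic}
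\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,\Delta)$ be a projective Campana orbifold in characteristic $p$ with a tame generically finite map to a semi-abelian variety.
We show that its separable curves satisfy Demailly's inequality outside a proper closed subset if and only if products of curves are not dense in $(X,\Delta)$.
For a surface with a tame generically finite Albanese map, curves of bounded genus thus have bounded degree exactly when the surface is not dominated by a product of curves.
We also decide when Bartsch's finiteness theorem for maps into abelian varieties with tangency conditions holds over finite fields, and we obtain degree bounds which are uniform in $p$.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

We determine when the degree of a curve on a variety of maximal Albanese dimension is bounded in terms of its genus in positive characteristic, provided that the Albanese map is tame.
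In characteristic zero, such a bound holds outside a proper closed subset exactly for the varieties of general type.
In characteristic $p$, graphs of Frobenius show that it fails for every product of two curves.
We prove that products are the only obstruction.

We allow tangency conditions, which we express in Campana's language \cite{Campana}.
Let $k$ be an algebraically closed field.
For us, a \emph{Campana orbifold} $(X,\Delta)$ is a projective variety $X$ over $k$ together with a formal sum $\Delta=\sum_i(1-\frac{1}{m_i})D_i$, where the $D_i$ are effective Cartier divisors and $m_i\in\mathbb{N}_{\geq 2}\cup\{\infty\}$.
No smoothness is required.
An \emph{orbifold curve} is a morphism $f\colon C\to X$ from a smooth connected quasi-projective curve such that $df\neq 0$, such that $f(C)\nsubseteq\supp\Delta$, and such that each point of $f^*D_i$ has multiplicity at least $m_i$.
Note that separability is part of this definition.
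Fixing an ample line bundle $\mathcal{L}$ on $X$ and writing $\overline{C}$ for the smooth projective model of $C$, we put
\[ \deg f:=\deg_{\overline{C}}f^*\mathcal{L},\qquad \chi(C):=2g(\overline{C})-2+\#(\overline{C}\setminus C). \]
Let $Z\subseteq X$ be closed.
We call $(X,\Delta)$ \emph{algebraically hyperbolic modulo $Z$} if there is a constant $\alpha>0$ with $\deg f\leq\alpha\,\chi(C)$ for all orbifold curves not contained in $Z$.
We call it \emph{bounded modulo $Z$} if the degree of these curves is bounded by some function of $\chi(C)$.

A \emph{product} in $(X,\Delta)$ is a morphism $\phi\colon C\times C'\to X$, with $C$ and $C'$ smooth connected curves, such that the maps $\phi(\cdot,y)$ for $y\in C'(k)$ are orbifold curves and are not all equal.
In other words, it is a curve in one of the $\Hom$-schemes of separable maps into $(X,\Delta)$.
We denote by $\Prod(X,\Delta)$ the Zariski closure of the union of the images of all products.

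Finally, let $X^\circ\subseteq X$ be the complement of the $D_i$ with $m_i=\infty$.
We say that $(X,\Delta)$ has \emph{maximal Albanese dimension} if there is a morphism $\pi\colon X^\circ\to G$ to a semi-abelian variety which is generically finite onto its image.
We call $\pi$ \emph{tame} if the separable part of the resulting extension of function fields has a Galois closure whose degree is invertible in $k$.
In characteristic $p$, this includes immersions, purely inseparable covers, Galois covers of degree prime to $p$, and all maps of separable degree less than $p$.

\begin{alphtheorem}\label{main_thm}
Let $k$ be an algebraically closed field of characteristic $p>0$.
Let $(X,\Delta)$ be a Campana orbifold over $k$ such that $X^\circ$ has a tame generically finite morphism to a semi-abelian variety.
Then the following are equivalent.
\begin{enumerate}
\item $(X,\Delta)$ is algebraically hyperbolic modulo a proper closed subset.
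\item $(X,\Delta)$ is bounded modulo a proper closed subset.
\item $\Prod(X,\Delta)\neq X$.
\end{enumerate}
\end{alphtheorem}

For surfaces without boundary, this becomes a statement about embedded curves.

\begin{alphcorollary}\label{cor_surfaces}
Let $X$ be a projective surface over an algebraically closed field of characteristic $p>0$ which has a tame generically finite morphism to an abelian variety.
Then the following are equivalent.
\begin{enumerate}
\item There is an $\alpha>0$ such that all but finitely many integral curves $C\subseteq X$ satisfy $\deg C\leq\alpha(2g-2)$, where $g$ is the geometric genus of $C$.
\item For every $g$, the integral curves of geometric genus $g$ on $X$ have bounded degree.
\item There is no dominant rational map from a product of two curves to $X$.
\end{enumerate}
\end{alphcorollary}

Bartsch \cite{Bartsch} proved that, over a finitely generated field of characteristic zero, a variety has only finitely many nonconstant maps to $(A,\Delta)$ when $A$ is a geometrically simple abelian variety and $\Delta\neq0$ has simple normal crossings support.
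The $\Hom$-schemes in his proof can have positive dimension, and he applies Faltings's theorem to them.
Over finite fields, these positive-dimensional components are precisely what makes finiteness fail.

\begin{alphtheorem}\label{thm_abelian}
Let $A$ be an abelian variety over an algebraically closed field $k$ of characteristic $p>0$, let $(A,\Delta)$ be a Campana orbifold, and put $P:=\Prod(A,\Delta)$.
\begin{enumerate}
\item $P$ is the smallest closed subset modulo which $(A,\Delta)$ is algebraically hyperbolic.
\item For every smooth curve $C$, only finitely many orbifold curves $C\to(A,\Delta)$ are not contained in $P$.
\item If $k=\overline{\mathbb{F}}_p$ and $P\neq\emptyset$, then there are a curve $C$ and infinitely many orbifold curves $C\to(A,\Delta)$, all defined over one finite field.
\end{enumerate}
\end{alphtheorem}

The argument also allows the characteristic to vary, and then no tameness assumption is needed.

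\begin{alphtheorem}\label{thm_uniform}
Let $R$ be a finitely generated domain of characteristic zero, let $k$ be an algebraic closure of $\Frac R$, and let $(X,\Delta)$ be a Campana orbifold of maximal Albanese dimension over $k$.
Let $\mathcal{X}$ be an integral projective model of $X$ over $R$ on which $\mathcal{L}$ and the $D_i$ are defined, with $\mathcal{L}$ ample.
Then $\Prod(X,\Delta)\neq X$ if and only if the following holds.
\begin{itemize}
\item[$(*)$] There are an $\alpha>0$ and a proper closed subset $Z\subsetneq\mathcal{X}$ such that, for every homomorphism from $R$ to an algebraically closed field $l$, every orbifold curve $f\colon C\to(\mathcal{X}_l,\Delta_l)$ not contained in $Z_l$ satisfies $\deg f\leq\alpha\,\chi(C)$.
\end{itemize}
\end{alphtheorem}

The main task is to build a product out of a sequence of curves with $\chi(C)/\deg f\to0$, whose genera may be unbounded.
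We pass to an ultraproduct and regard the functions of small degree as constants.
The Taylor expansion of the limit curve is then a formal family of arcs in $X$, parametrized by a variety $U$ on which every regular function is constant.
Using the group law and Artin approximation, we replace it by a family of algebraic arcs which converges on the open unit disc at each prime divisor of $U$.
The positivity of the Hodge bundle then forces the curves carrying these arcs to have constant moduli.

We add three remarks on the hypotheses.

\begin{remark}
Separability has to be imposed.
Otherwise one could compose any curve with a power of Frobenius, which increases its degree and all its contact orders without changing $\chi$.
\end{remark}

\begin{remark}
Products occur on simple abelian surfaces with smooth boundary, as the following example from \cite{Bartsch} shows.
Let $C$ be a curve of genus $2$ with hyperelliptic involution $\sigma$ and let $\Theta\subseteq\Pic^1(C)$ be its image.
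For $y\neq\sigma(y)$, the map $x\mapsto[x]+[y]-[\sigma(y)]$ meets $\Theta$ only at $x=\sigma(y)$, with multiplicity $2$.
Hence $\Prod(\Pic^1(C),\frac12\Theta)$ is the whole surface.
If $C$ is defined over a finite field and has geometrically simple Jacobian, Theorem \ref{thm_abelian} shows that Bartsch's theorem fails in characteristic $p$, even for separable maps.
\end{remark}

\begin{remark}
We do not know whether Theorem \ref{main_thm} holds without tameness.
This hypothesis is used once, to apply Abhyankar's lemma in the proof of Lemma \ref{approximation}.
\end{remark}

\subsection{Relation to other work}

In characteristic zero, algebraic hyperbolicity modulo a proper closed subset is due to Yamanoi \cite{Yamanoi15} for varieties of general type and maximal Albanese dimension.
For Campana orbifolds on abelian varieties it is due to Javanpeykar and Rousseau \cite{JR}, and Corvaja and Zannier \cite{CZ08} treated logarithmic cases in dimension two.
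Proofs of the conjectures of Lang and Vojta in characteristic zero were announced in December 2026; see \cite{OpenAI} and the account in \cite{GHX}.
We do not use these results, and the example of a product shows that their geometric conclusions do not carry over to characteristic $p$.

In positive characteristic, maps from a \emph{fixed} curve to a \emph{subvariety} of a semi-abelian variety are governed by the theorems of Hrushovski \cite{Hrushovski} and Moosa--Scanlon \cite{MS}, where sums of Frobenius orbits appear.
Corvaja and Zannier \cite{CZ13} proved a gcd estimate on $\mathbb{G}_m^2$ with an additional term depending on $p$.
Theorem \ref{main_thm} allows ramified covers, tangency conditions, and curves of any genus and degree.
For varieties which are not dominated by products of curves, first constructed by Serre, see \cite{Schoen}.
Products are also a known obstruction to the method of jet differentials over $\mathbb{C}$ \cite{DR}.

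Several of our tools have earlier sources.
The use of derivations and logarithmic derivatives follows Buium \cite{Buium} and Hrushovski \cite{Hrushovski}.
Our valuations on an ultraproduct are a variant of those in the theory of globally valued fields \cite{GVF}.
Lemma \ref{codim_two} adapts the jet argument of Yamanoi \cite{Yamanoi04} to Hasse derivatives.
Lemma \ref{recognize} rests on the principle of Arakelov and Szpiro \cite{Szpiro} that a section of a non-isotrivial family of curves has negative normal bundle.

\section{Proof of the main results}

\subsection{Curves coming from products}

We begin with the easy direction, which holds for every Campana orbifold.

\begin{lemma}\label{frobenius}
Let $k$ have characteristic $p>0$ and let $\phi\colon C\times C'\to X$ be a product in $(X,\Delta)$ whose image is not contained in the closed subset $Z$.
Then $(X,\Delta)$ is not bounded modulo $Z$.
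If $k=\overline{\mathbb{F}}_p$, this is witnessed by orbifold curves with a common source, all defined over one finite field.
\end{lemma}
\begin{proof}
Let $W\subseteq C\times C'$ be the dense open subset on which $\phi$ avoids $Z\cup\supp\Delta$ and has nonzero derivative in the direction of $C$.
Fix an integer $n>2\max(g(\overline{C}),g(\overline{C'}))$ prime to $p$.
Let $q$ be a power of $p$ exceeding all finite $m_i$, and let $C'_q\to\overline{C'}$ be the purely inseparable cover of degree $q$.
It has the same genus as $\overline{C'}$.
On $\overline{C}\times C'_q$, the exterior product of two line bundles of degree $n$ is very ample.
A general member $\overline{\Gamma}$ of its linear system is a smooth connected curve whose genus does not depend on $q$.
It is separable of degree $n$ over both factors, meets the preimage of $W$, and avoids the finitely many points above the indeterminacy locus of $\phi$.

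Let $\Gamma\subseteq\overline{\Gamma}$ be the preimage of $C\times C'$, so that $\chi(\Gamma)$ is bounded independently of $q$.
Let $(\rho,\rho')\colon\Gamma\to C\times C'$ be the natural map and put $f_q:=\phi\circ(\rho,\rho')$.
At a point $x\in\Gamma$, the map $\rho'$ is constant modulo $\mathfrak{m}_x^q$, so $f_q$ agrees with $\phi(\rho(\cdot),\rho'(x))$ modulo $\mathfrak{m}_x^q$.
Hence $f_q$ is an orbifold curve, and it is not contained in $Z$.
For general $(x,y)\in C\times C'$ we have
\[ \deg f_q=n\bigl(\deg\phi(\cdot,y)+q\deg\phi(x,\cdot)\bigr), \]
which tends to infinity with $q$.

If $k=\overline{\mathbb{F}}_p$, choose $\overline{\Gamma}$ in $\overline{C}\times\overline{C'}$ first.
Then choose a field $\mathbb{F}_{q_0}$ of definition for all the data, including the punctures, the indeterminacy points and one point of $\overline{\Gamma}\cap W$.
If $q$ is a large power of $q_0$, then $C'_q=\overline{C'}$ and the same curve $\Gamma$ can be used.
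\end{proof}

\subsection{Recognizing a product}

From now on, $k$ has arbitrary characteristic.
For a discrete valuation ring $O$, we consider the Dedekind scheme $\mathbb{D}_O:=\Spec(O[[s]]\otimes_O\Frac O)$, which plays the role of the open unit disc.

\begin{definition}
Let $O\supseteq k$ be a discrete valuation ring with fraction field $F$, and let $\Phi\in X(F[[s]])$ satisfy $\Phi(0)\notin\supp\Delta$.
We say that $\Phi$ is an \emph{orbifold disc at $O$} if there is a discrete valuation ring $O'$, finite over $\widehat{O}$, such that $\Phi$ is induced by a morphism $\mathbb{D}_{O'}\to X$ under which each $D_i$ pulls back to a divisor all of whose points have multiplicity at least $m_i$.
\end{definition}

This property is preserved by finite extensions of $F$.
In the next proof we use two standard facts.
First, N\'eron models commute with extensions of discrete valuation rings which preserve a uniformizer and have separable residue extension \cite[\S7.2]{BLR}.
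Second, for each $g$ there are Siegel modular forms $\theta_0,\dots,\theta_r$ over $\mathbb{Z}$, of a common weight $w\geq1$, which define a morphism $\mathcal{A}_g\to\mathbb{P}^r$ with finite fibers and extend to a toroidal compactification \cite[Theorems IV.5.7 and V.2.3]{FC}.
In particular, $\theta_j(J,\omega_1\wedge\dots\wedge\omega_g)$ is integral if $J$ has semi-abelian reduction and the $\omega_i$ form a basis of the invariant differentials on its N\'eron model.

\begin{lemma}\label{recognize}
Let $k'\supseteq k$ be algebraically closed, and let $U$ be a normal variety over $k'$ with $\mathcal{O}(U)=k'$ and function field $F$.
Let $\Phi\in X(F[[s]])$ be algebraic over $F(s)$, nonconstant modulo $s^2$, and an orbifold disc at every prime divisor of $U$.
Then there are a smooth curve $C$ over $k'$, a point $c\in C(k')$ and an orbifold curve $\phi\colon C_{\overline{F}}\to(X,\Delta)_{\overline{F}}$ with $\phi(c)=\Phi(0)$.
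\end{lemma}
\begin{proof}
The hypotheses persist if we replace $F$ by a finite extension and $U$ by its normalization there, and we do so whenever convenient.
Choose a smooth projective curve $C_1$ of genus $2$ over $k'$, a point $c_1$ on it, and a local parameter $s$ at $c_1$, so that $k'(s)\subseteq k'(C_1)\subseteq k'((s))$.
We may assume that the subfield of $F((s))$ generated by $F$, by $k'(C_1)$ and by the coordinates of $\Phi$ is the function field of a smooth projective curve $\Gamma$ over $F$.
This curve has a point $c\in\Gamma(F)$ with local parameter $s$, a finite morphism $\rho\colon\Gamma\to C_{1,F}$, and a morphism $\phi\colon\Gamma\to X$ whose expansion at $c$ is $\Phi$.
Its genus $g$ is at least $2$.

We first show that $\Gamma$ is isotrivial.
Let $J$ be its Jacobian, and write a basis of its regular differentials as $\omega_i=h_i(s)\,ds$ with $h_i\in F[[s]]$.
Fix $g$ columns of the matrix of coefficients of $h_1,\dots,h_g$ whose determinant $\delta$ is nonzero.
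The elements
\[ u_j:=\theta_j(J,\omega_1\wedge\dots\wedge\omega_g)\,\delta^w\in F \]
do not depend on the basis.
Let $O$ be the local ring of a prime divisor of $U$.
Take $O'$ as in the definition, so large that $J$ has semi-abelian reduction over $O'$, and compute $u_j$ with a basis of the invariant differentials on the N\'eron model $\mathcal{N}$ over $O'$.
The function field of $\Gamma$ lies in $Q:=\Frac O'[[s]]$, which gives a point of $\Gamma(Q)\subseteq J(Q)$.
For each height one prime $\mathfrak{q}$ of $O'[[s]]$, this point extends to a morphism $\Spec O'[[s]]_{\mathfrak{q}}\to\mathcal{N}$.
Indeed, this follows from the first fact above if $\mathfrak{q}$ is generated by a uniformizer of $O'$, and from the properness of $J$ otherwise.
Pulling back $\omega_i$ and contracting with $d/ds$, we find that $h_i\in O'[[s]]_{\mathfrak{q}}$ for all $\mathfrak{q}$, so $h_i\in O'[[s]]$.
Thus $u_j\in O'\cap F=O$.
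It follows that $u_j\in\mathcal{O}(U)=k'$ for all $j$.
So $J$ has constant moduli, and by Torelli's theorem we may assume that $\Gamma=\overline{C}_F$ for a curve $\overline{C}$ over $k'$.
Since $H^0(\Gamma,\rho^*T_{C_1})=0$, the map $\rho$ is rigid and hence defined over $k'$.
Therefore $c\in\rho^{-1}(c_1)$ and the function $s$ are defined over $k'$ as well.

We may assume that all points of $\phi^{-1}(\supp\Delta)$ are $F$-rational.
Let $x$ be one of them which is not defined over $k'$.
Choose a nonconstant $\xi\in k'(\overline{C})$ whose only pole is $c$.
Then $\xi(x)\in F\setminus k'$ has a pole at some prime divisor of $U$, with local ring $O$, and there $x$ specializes to $c$.
So $x$ is the image of the point $s=s(x)$ of $\mathbb{D}_{O'}$, and $s-s(x)$ is a local parameter on both curves.
As $\Phi$ is an orbifold disc at $O$, the multiplicity conditions hold at $x$.
They can thus fail only at finitely many points of $\overline{C}(k')\setminus\{c\}$, and we let $C$ be the complement of these points.
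\end{proof}

\subsection{The limit of a sequence of curves}\label{limit}

Let $(X,\Delta)$ be a Campana orbifold over $k$ with a tame generically finite morphism $\pi\colon X^\circ\to G$.
Let $R$ and $\mathcal{X}$ be as in Theorem \ref{thm_uniform}, or else let $R=k$ and $\mathcal{X}=X$.
Throughout this subsection we assume that $(*)$ fails.

A curve with $\chi\leq0$ has separable endomorphisms of arbitrarily large degree.
Hence, for every pair $\nu=(\alpha,Z)$ with $Z\subsetneq\mathcal{X}$ closed, there is an orbifold curve $f_\nu\colon C_\nu\to\mathcal{X}$ over some algebraically closed field $l_\nu$, not contained in $Z$, with
\[ d_\nu:=\deg f_\nu>\alpha\max(1,\chi(C_\nu)). \]
The pairs $\nu$ form a directed set, and we fix an ultrafilter containing its final segments.
All ultraproducts, and the symbols $O(d)$ and $o(d)$, refer to this ultrafilter.
Let $K$ be the ultraproduct of the fields $l_\nu(C_\nu)$.
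The $f_\nu$ define a point $f\in\mathcal{X}(K)$ above the generic point of $\mathcal{X}$.
So $R$ embeds into the ultraproduct of the $l_\nu$, and we extend this embedding to $k$.
Then $f\in X(K)$ lies above the generic point of $X$.
Any finite collection of varieties and morphisms over $k$ induces a corresponding collection over $l_\nu$ for almost all $\nu$.

Let $\Div$ be the ultraproduct of the groups $\Div(\overline{C}_\nu)$, which is a lattice-ordered group.
Each $y\in K^\times$ has a divisor $\dv(y)$ and a polar divisor $(y)_\infty$ in $\Div$.
We call $N\in\Div$ \emph{negligible} if $\deg|N|=o(d)$, and we put
\[ \kappa:=\{y\in K^\times : \dv(y)\text{ is negligible}\}\cup\{0\}. \]

Choose a function $t_\nu$ on $\overline{C}_\nu$ with a single pole, of order $2g(\overline{C}_\nu)+1$ or $2g(\overline{C}_\nu)+2$, such that this order is invertible in $l_\nu$.
The $t_\nu$ define an element $t\in\kappa$.
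The Hasse derivatives with respect to the $t_\nu$ induce operators $\partial_j$ on $K$ with $\partial_i\partial_j=\binom{i+j}{i}\partial_{i+j}$, and
\[ \tau\colon K\to K[[s]],\qquad \tau(y):=\sum_{j\geq0}\partial_j(y)s^j \]
is a homomorphism of $k$-algebras.
A subring or an ideal is called \emph{stable} if it is preserved by all $\partial_j$.
If $K$ has characteristic $p>0$ and $q$ is a power of $p$, then each $y\in K$ can be written as
\begin{equation}\label{components}
y=\sum_{i<q}t^iy_i^q,\qquad\text{and}\qquad y_i^q\in\sum_{j<q}\mathbb{F}_p[t]\,\partial_j(y).
\end{equation}
The second assertion follows by solving the unitriangular system $\partial_j(y)=\sum_i\binom{i}{j}t^{i-j}y_i^q$, $j<q$.

Let $E_\nu$ be the sum of the punctures of $C_\nu$, the pole of $t_\nu$, and three times the divisor of zeros of $dt_\nu$.
The resulting $E\in\Div$ is negligible.
At a point $x$ outside $E_\nu$, the $\partial_j$ preserve the local ring and compute Taylor coefficients.
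At every point $x$, we have
\begin{equation}\label{order}
\ord_x\partial_j(y)\geq\ord_x y-j\max(1,\ord_xE_\nu).
\end{equation}
To see this, let $z$ be a local parameter at $x$.
If $t_\nu$ is regular at $x$ and $t':=dt_\nu/dz$, then solving $t_\nu(\tau(z))=t_\nu(z)+s$ shows that $(\tau(z)-z)/t'$ is a power series in $s/t'^2$ with integral coefficients.
So $\tau(y)/y$ is a power series in $s/(zt'^2)$ with integral coefficients.
At the pole we can take a formal parameter with $t_\nu=z^{-n}$, and then $\tau(z)/z=(1+sz^n)^{-1/n}$ is integral.

\begin{definition}
A homomorphism $v$ from $\Div$ to a totally ordered abelian group is \emph{admissible} if it commutes with minima and vanishes on negligible divisors.
It defines a valuation $v(y):=v(\dv(y))$ of $K$, whose valuation ring we denote by $O_v$.
\end{definition}

If $W$ is an affine variety whose coordinate ring is embedded in $K$, we write $N_W$ for the sum of $E$ and the polar divisors of a finite set of generators of $\mathcal{O}(W)$.
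If $\mathcal{O}(W)\subseteq O_v$, then $v(N_W)=0$.

\begin{lemma}\label{valuations}
The following statements hold.
\begin{enumerate}
\item The intersection of the rings $O_v$, for $v$ admissible, is $\kappa$.
\item Each $O_v$ is stable.
\item If $e$ is a local equation of $D_i$ at the center of $v$ on $X$ and $v(e)>0$, then $v(\partial_je)>0$ for all $j<m_i$.
\end{enumerate}
In particular, $\kappa$ is a stable subfield which is algebraically closed in $K$, and $f\notin X(\overline{\kappa})$.
\end{lemma}
\begin{proof}
Clearly $\kappa\subseteq O_v$.
Let $y\notin\kappa$, so that $N:=(y)_\infty$ is not negligible.
Among the convex lattice subgroups of $\Div$ which contain the negligible divisors but not $N$, choose a maximal one, say $\mathfrak{p}$.
Suppose that the positive and negative parts $M^+$ and $M^-$ of some $M\in\Div$ both lie outside $\mathfrak{p}$.
By maximality, there are $n\in\mathbb{N}$ and $M'\in\mathfrak{p}$ with $N\leq nM^++M'$ and $N\leq nM^-+M'$.
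Then $N\leq M'$, which is absurd.
So $\Div/\mathfrak{p}$ is totally ordered, and the quotient map is admissible with $v(y)<0$.
This proves (1).

Statement (2) follows from the inequality $(\partial_jy)_\infty\leq(j+1)(y)_\infty+jE$.

For (3), let $W\subseteq X$ be an affine neighborhood of the center on which $e$ defines $D_i$.
It suffices to show that
\[ (j+1)\dv(\partial_je)\geq\dv(e)-j(e)_\infty-j(j+1)N_W. \]
On the support of $N_W$ this follows from \eqref{order}.
At any other point, $\partial_je$ is regular and the order $n$ of $e$ is either zero or at least $m_i\geq j+1$.
In the second case, $(j+1)(n-j)\geq n$.

Finally, $\kappa$ is closed under inversion, and it is a stable ring which is integrally closed in $K$ by (1) and (2).
If $f$ were in $X(\overline{\kappa})$, its coordinates would lie in $\kappa$, and we would get $d=o(d)$.
\end{proof}

We now use the group structure.
Put $a:=\pi(f)\in G(K)$ and $F_0:=\kappa(a)$.
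By a \emph{stable model} we mean an integral projective $\kappa$-scheme with function field $F_0$ whose local rings are stable.
Fix a projective compactification $\overline{G}$ of $G$ to which the action of $G$ extends.

\begin{lemma}\label{log_derivative}
The arc $\gamma:=\tau(a)-a$ lies in $G(\kappa[[s]])$, and the closure of $a$ in $\overline{G}_\kappa$ is a stable model.
\end{lemma}
\begin{proof}
Write $G$ as an extension of an abelian variety $A$ by a torus $T$, and let $v$ be admissible.
Choose an affine neighborhood $W\subseteq A$ of the center of $v$ over which the $T$-torsor $G$ is trivial, and write $a=(\overline{a},y)\in W\times T$.
The coordinates $y_r$ of $y$ have no zeros or poles outside $N_W$.
So \eqref{order} gives $\dv(\partial_jy_r)\geq\dv(y_r)-jN_W$, that is, $\tau(y_r)/y_r\in1+sO_v[[s]]$.
Viewing $y$ as a point of $G(K)$, we see that both $a-y$ and $\tau(a)-y$ lie in $G(O_v[[s]])$.
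Hence so does $\gamma$.
Since $\gamma(0)=0$, we can apply Lemma \ref{valuations}(1) to the coordinates of $\gamma$ in an affine neighborhood of the origin, and the first claim follows.

If $W\subseteq\overline{G}$ is an affine open containing $a$ and $\Lambda\subseteq K$ is the image of $\mathcal{O}(W)\otimes_k\kappa$, then $\tau(a)=a+\gamma$ lies in $W(\Lambda[[s]])$.
So $\Lambda$ and its localizations are stable.
\end{proof}

\begin{lemma}\label{codim_two}
Let $V$ be a stable model and let $v$ be admissible.
If the center $Z$ of $v$ on $V$ has codimension at least two, then the maximal ideal of $\mathcal{O}_{V,Z}$ is stable.
\end{lemma}
\begin{proof}
Let $\mathcal{M}$ be very ample on $V$, and let $W$ be an affine open meeting $Z$ which is the non-vanishing locus of a section $\sigma_0$ of $\mathcal{M}$.
Let $g_1,\dots,g_r$ be nonzero generators of the ideal $I\subseteq\mathcal{O}(W)$ of $Z$.
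Let $T\in\Div$ be the reduced divisor of the points outside $N_W$ at which all $g_i$ vanish.
We first show that $T$ is negligible.

Let $H_j\subseteq H^0(V,\mathcal{M}^\ell)$ consist of the sections whose local representatives $u$ satisfy $\partial_iu|_Z=0$ for all $i<j$.
By the Leibniz rule, this condition does not depend on the local trivialization, and $u\mapsto\partial_ju|_Z$ defines a $\kappa$-linear map $H_j\to H^0(Z,\mathcal{M}^\ell)$ with kernel $H_{j+1}$.
As $\dim Z\leq\dim V-2$, there is thus an $\epsilon>0$ such that $H_n\neq0$ for all large $\ell$ and $n:=\lfloor\epsilon\ell^2\rfloor$.
Dividing a nonzero element of $H_n$ by $\sigma_0^\ell$, we obtain $u\in\mathcal{O}(W)$ with $\partial_ju\in I$ for all $j<n$.
Each such $\partial_ju$ is a combination of the $g_i$ whose coefficients are polynomials over $\kappa$ in the generators of $\mathcal{O}(W)$.
Hence $u$ vanishes to order at least $n$ at all but $o(d)$ points of $T$.
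On the other hand, $u$ is a polynomial of degree at most $\ell$ over $\kappa$ in finitely many fixed elements of $F_0$, and these have degree $O(d)$.
So $n\deg T\leq\beta\ell d+o(d)$ with $\beta$ independent of $\ell$.
Letting $\ell$ grow gives $\deg T=o(d)$.

Suppose now that the maximal ideal is not stable, say $\partial_jg_1\notin I$.
By \eqref{order} and the definition of $T$,
\[ \min_i\dv(g_i)\leq|\dv(\partial_jg_1)|+j(T+N_W). \]
But $v$ is positive on the left hand side and zero on the right hand side.
\end{proof}

The next lemma translates the tangency conditions into a factorization.

\begin{lemma}\label{factorization}
Let $F\subseteq K$ be a stable field containing $\kappa(f)$.
Let $v$ be admissible, and assume that $O:=O_v\cap F$ is a discrete valuation ring whose maximal ideal $\mathfrak{m}$ is not stable.
Then there is a $\varpi\in K$ such that $\varpi^q$ is a uniformizer of $O$ for some power $q$ of the characteristic exponent, and such that the local equations $e_i$ of the $D_i$ at the center of $v$ satisfy
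\[ e_i=\epsilon_i\varpi^{\mu_i},\qquad \epsilon_i\in O^\times,\qquad \mu_i=0\ \text{ or }\ m_i\leq\mu_i<\infty. \]
\end{lemma}
\begin{proof}
Let $q$ be minimal with $\partial_q\mathfrak{m}\nsubseteq\mathfrak{m}$.
Then $\binom{q}{i}=0$ in $K$ for $0<i<q$, so $q$ is a power of the characteristic exponent.
If $q=1$, let $\varpi$ be any uniformizer.
Otherwise, apply \eqref{components} to a uniformizer $y$.
All $y_i^q$ lie in $\mathfrak{m}$, so one of them is a uniformizer, which we call $\varpi^q$.
In both cases, the Leibniz rule and the choice of $q$ show that $\tau(\varpi^q)$ modulo $\mathfrak{m}$ has order exactly $q$ in $s$.
Write $e_i=\epsilon_i\varpi^{\mu_i}$ with $\epsilon_i\in O^\times$ and $q\mid\mu_i$.
Then $\tau(e_i)$ modulo $\mathfrak{m}$ has order $\mu_i$, and we conclude by Lemma \ref{valuations}(3).
\end{proof}

Let $X_0\subseteq\overline{G}$ be the closure of the image of $\pi$.
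Choose an effective Cartier divisor $B$ on $\overline{G}$ which contains $\overline{G}\setminus G$ but not $X_0$, and which is so large that the following holds.
The open set $\pi^{-1}(X_0\setminus B)$ is disjoint from $\supp\Delta$, and on it $\pi$ factors as a finite radicial morphism followed by a finite \'etale cover $X_1\to X_0\setminus B$.
By tameness, the order of the monodromy group of this cover is invertible in $k$.
We write $b$ for local equations of $B$, and we put $k':=\overline{\kappa}\subseteq\overline{K}$ and $\Phi:=\tau(f)$.

\begin{lemma}\label{parameter_space}
There is a normal variety $U$ over $k'$ with $\mathcal{O}(U)=k'$, whose function field $F'\subseteq\overline{K}$ satisfies $\Phi\in X(F'[[s]])$, and there is a finite set $\Sigma$ of local rings of prime divisors of $U$, such that the local ring $O$ of any prime divisor of $U$ has the following property.
\begin{enumerate}
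\item If $O\notin\Sigma$, then $b(a+\gamma)\in b(a)\,O[[s]]$, where $b$ defines $B$ at the center of $O$.
\item If $O\in\Sigma$, then $\Phi\in X^\circ(O[[s]])$ and $e_i(\Phi)=\eta_iw^{\mu_i}$, with $\eta_i\in O[[s]]^\times$, $w\in O[[s]]$, and $\mu_i=0$ or $m_i\leq\mu_i<\infty$.
\end{enumerate}
Moreover, $\Phi$ and the series $\eta_i$ and $w$ are algebraic over $F'\otimes_{k'}k'[[s]]$.
\end{lemma}
\begin{proof}
On the stable model of Lemma \ref{log_derivative}, the functions $\partial_j(b(a))$ for $j\geq0$ generate a stable ideal sheaf $\mathcal{J}$.
Let $V$ be its blow-up.
If a local section $g$ of $\mathcal{J}$ generates $\mathcal{J}\mathcal{O}_V$ on a chart, then $\tau(g)/g\in1+s\mathcal{O}_V[[s]]$ there.
It follows that $\tau(g'/g)\in\mathcal{O}_V[[s]]$ for all $g'\in\mathcal{J}$, so $V$ is again a stable model.
Let $M\subseteq V$ be the effective Cartier divisor with local equations $b(a)/g$.
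The coefficients of $\tau(b(a))/g$ generate the unit ideal, and hence so do those of $\tau(b(a)/g)$.
Thus no point of $M$ has a stable maximal ideal.
By Lemma \ref{codim_two}, an admissible valuation whose center lies in $M$ is centered at the generic point of a component of $M$.

Next we find a stable finite extension $F\subseteq K$ of $F_0$ which contains $\kappa(f)$.
The separable closure $F_1$ of $F_0$ in $\kappa(f)$ is stable by Hensel's lemma, which suffices in characteristic zero.
In characteristic $p$, take $F:=K\cap F_1^{1/q}$ with $q$ a large power of $p$.
This field is stable because $(\partial_jy)^q=\partial_{jq}(y^q)$.
It is finite over $F_1$ because $[\kappa:\kappa^p]\leq p$ by \eqref{components} and Lemma \ref{valuations}.

As $v$ runs over the admissible valuations centered in $M$, the rings $O_v\cap F$ form a finite set $\Sigma_0$ of discrete valuation rings, none of which has a stable maximal ideal.
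Apply Lemma \ref{factorization} to each of them.
The coefficients of the resulting series $\tau(\varpi)$ lie in a finite purely inseparable extension $F'$ of $k'F$.
Let $Y$ be the normalization of $V$ in $F'$, which is a normal projective variety over $k'$.
Let $\Sigma$ consist of the local rings of those components of the preimage of $M$ which lie above a ring in $\Sigma_0$, and let $U\subseteq Y$ be the complement of the remaining components.

Property (1) holds because $b(a)$ generates $\mathcal{J}\mathcal{O}_V$ outside $M$.
Property (2) holds with $\eta_i=\tau(\epsilon_i)$ and $w=\tau(\varpi)$; here $\mu_i=0$ whenever $m_i=\infty$.
The last assertion holds because $\tau(F_0)\subseteq\Frac(F'\otimes_{k'}k'[[s]])$ by Lemma \ref{log_derivative}, while $f$, $\epsilon_i$ and $\varpi$ are algebraic over $F_0$.

It remains to show that $\mathcal{O}(U)=k'$.
Let $u\in F'\setminus k'$.
Its minimal polynomial over $K$ has a coefficient outside $\kappa$.
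By Lemma \ref{valuations}(1), some admissible valuation therefore has an extension $\overline{v}$ to $\overline{K}$ with $\overline{v}(u)<0$.
The center of $\overline{v}$ on $Y$ either lies outside the preimage of $M$ or is the generic point of a divisor in $\Sigma$.
In both cases it lies in $U$, so $u\notin\mathcal{O}(U)$.
\end{proof}

The arc $\Phi$ need not be algebraic over $F'(s)$.
To correct this, we use the approximation theorem of Artin and Popescu \cite[Tag 07QY]{Stacks}: over an excellent henselian local ring, a solution of a system of polynomial equations in the completion can be approximated to any order by solutions in the ring itself.
If the completion is a domain, it follows that the ring is algebraically closed in it.

\begin{lemma}\label{approximation}
There is a $\Phi'\in X(F'[[s]])$ with $\Phi'\equiv\Phi$ modulo $s^2$ which is algebraic over $F'(s)$ and is an orbifold disc at every prime divisor of $U$.
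\end{lemma}
\begin{proof}
Let $O\in\Sigma\cup\{F'\}$.
For a $k'[s]$-subalgebra $S\subseteq k'[[s]]$, let $O_S$ be the localization of $O\otimes_{k'}S$ at the preimage of the maximal ideal of $O[[s]]$, and let $O_S^h$ be its henselization.
The ring $O_{k'[[s]]}$ is essentially of finite type over $k'[[s]]$, hence excellent, and its completion is $\widehat{O}[[s]]$.
So $\Phi$, and for $O\in\Sigma$ also $\eta_i$ and $w$, are defined over $O^h_{k'[[s]]}$.
This ring is the direct limit of the $O_S^h$ with $S$ finitely generated.
As $\Sigma$ is finite, we can choose one finitely generated $S$ such that $\gamma\in G(S)$ and such that, for each $O$, these data and the identities
\[ \pi(\Phi)=a+\gamma,\qquad e_i(\Phi)=\eta_iw^{\mu_i} \]
descend to $O_S^h$.
Approximation over the henselization of $k'[s]_{(s)}$ gives a homomorphism of $k'[s]$-algebras $\psi\colon S\to k'[[s]]$ which is congruent to the inclusion modulo $s^2$ and whose image is algebraic over $k'(s)$.
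Put $\gamma':=\psi(\gamma)$.

For each $O$, the map $\psi$ induces a local homomorphism $O_S^h\to\widehat{O}[[s]]$ which agrees with the original one modulo $s^2$.
It sends $\Phi$ to a lift $\Phi'_O\in X^\circ(\widehat{O}[[s]])$ of $a+\gamma'$.
We put $\Phi':=\Phi'_{F'}$.
This arc is algebraic over $F'(s)$, because $\gamma'$ is so and $\pi$ is finite over $X_0\setminus B$.
Over a power series ring with coefficients in a field, a lift of $a+\gamma'$ is determined by its constant term $f$, since $\pi$ is composed of a radicial and an \'etale map there.
Hence $\Phi'_O=\Phi'$ for all $O\in\Sigma$.
The factorizations of the $e_i$ are preserved by $\psi$, so $\Phi'$ is an orbifold disc at each $O\in\Sigma$.

Now let $O\notin\Sigma$ be the local ring of a prime divisor of $U$, and define $O_S$ as before.
The element $b(a+\gamma)\in O_S$ is divisible by $b(a)$ in $O[[s]]$.
Since $(O/b(a))\otimes_{k'}S\to(O/b(a))[[s]]$ is injective, it is divisible by $b(a)$ already in $O_S$.
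Applying $\psi$, we find that $b(a+\gamma')\in b(a)(1+sO[[s]])$.
Thus $a+\gamma'$ defines a morphism $\mathbb{D}_{\widehat{O}}\to X_0\setminus B$.
Pull back the cover $X_1$ along it.
As the order of its monodromy group is invertible, Abhyankar's lemma \cite[Expos\'e XIII, \S5]{SGA1} shows that it extends to a finite \'etale cover of $\Spec O'[[s]]$, where $O'$ is obtained from $\widehat{O}$ by adjoining a root of a uniformizer.
The point $f$ gives a section of this cover over $s=0$, which extends to $O'[[s]]$ by Hensel's lemma.
So the image of $\Phi'$ in $X_1$ is defined over $Q:=\Frac O'[[s]]$.

Consequently, each affine coordinate $y\in(\Frac O')[[s]]$ of $\Phi'$ satisfies $y^q=h_1/h_2$ with $h_1,h_2\in O'[[s]]$ and $q$ a power of the characteristic exponent.
Then $(h_2y)^q$ has integral coefficients, hence so has $h_2y$, and $y\in Q$.
As $X$ is projective, $\Phi'$ is therefore induced by a morphism $\mathbb{D}_{O'}\to X$.
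Since $\pi$ is finite over $X_0\setminus B$, this morphism lands in $\pi^{-1}(X_0\setminus B)$ and so avoids $\supp\Delta$.
Thus $\Phi'$ is an orbifold disc at $O$.
\end{proof}

We summarize the outcome of this subsection.

\begin{proposition}\label{generic_product}
In the situation of \S\ref{limit}, where $(*)$ fails, there are algebraically closed fields $k\subseteq k'\subseteq\Omega$, a smooth curve $C$ over $k'$, a point $c\in C(k')$ and an orbifold curve $\phi\colon C_\Omega\to(X,\Delta)_\Omega$ such that $\phi(c)$ lies above the generic point of $X$ and $\phi(c)\notin X(k')$.
In particular, $\Prod(X,\Delta)=X$.
\end{proposition}
\begin{proof}
As the $f_\nu$ are separable, $\Phi$ is nonconstant modulo $s^2$, and so is $\Phi'$.
Apply Lemma \ref{recognize} to $\Phi'$.
We get $\phi(c)=\Phi'(0)=f$, which does not lie in $X(k')$ by Lemma \ref{valuations}.

Let $Z\subsetneq X$ be closed.
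Spread out $(C,c)$ over a $k$-variety $T_1$ with $k(T_1)\subseteq k'$.
Spread out $\phi$ and the points of the divisors $\phi^*D_i$ over a variety $T_2\to T_1$ with $k(T_2)\subseteq\Omega$.
After shrinking $T_2$, each of its closed points gives an orbifold curve with $\phi(c)\notin Z$.
Since $\phi(c)$ is not algebraic over $k(T_1)$, there is a smooth curve $C'$ mapping to a closed fiber of $T_2\to T_1$ along which $\phi(c)$ is nonconstant.
This gives a product over $k$ whose image is not contained in $Z$.
\end{proof}

\subsection{Conclusion}

The statements of the introduction now follow quickly.

\begin{proof}[Proof of Theorem \ref{main_thm}]
Clearly (1) implies (2), and (2) implies (3) by Lemma \ref{frobenius}.
If (1) fails, then $(*)$ fails for $R=k$, and (3) fails by Proposition \ref{generic_product}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_uniform}]
In characteristic zero, $\pi$ is always tame.
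So $\Prod(X,\Delta)\neq X$ implies $(*)$ by Proposition \ref{generic_product}.
Conversely, suppose that $\Prod(X,\Delta)=X$ and let $Z\subsetneq\mathcal{X}$ be closed.
There is a product whose image is not contained in $Z_k$.
It spreads out over a finitely generated $R$-algebra, and so it specializes to a product over some $l=\overline{\mathbb{F}}_p$ whose image is not contained in $Z_l$.
By Lemma \ref{frobenius}, applied to the closure of this image, no constant $\alpha$ works for $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_abelian}]
By Lemma \ref{frobenius}, every closed subset modulo which $(A,\Delta)$ is algebraically hyperbolic contains $P$.
Let $Z$ be a minimal such subset, and suppose that it has an irreducible component $W\nsubseteq P$.
If $W$ is a point or lies in $\supp\Delta$, then it contains no orbifold curve and can be omitted.
Otherwise, the $D_i$ restrict to Cartier divisors on $W$, the inclusion $W\to A$ is tame, and $\Prod(W,\Delta|_W)\subseteq P\cap W\neq W$.
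By Theorem \ref{main_thm}, we can replace $W$ by a proper closed subset.
Both cases contradict the minimality of $Z$, which proves (1).

By (1), the orbifold curves in (2) have bounded degree.
They are thus the closed points of a constructible subset of a finite type subscheme of $\underline{\Hom}_k(\overline{C},A)$.
If this set were infinite, a smooth curve would map nonconstantly into it, giving a product whose image is not contained in $P$.
This proves (2).
Statement (3) is the last part of Lemma \ref{frobenius}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_surfaces}]
Clearly (1) implies (2).
Suppose that $\phi\colon C\times C'\dashrightarrow X$ is dominant.
The construction in Lemma \ref{frobenius} gives maps $f_q$ of unbounded degree from curves of bounded genus; this part of it does not need separability.
We may arrange that these curves meet the open set on which $\phi$ is finite and flat.
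Then $f_q$ has degree at most $n\deg\phi$ onto its image.
So the images have bounded geometric genus and unbounded degree, and (2) implies (3).

Suppose that (1) fails.
Considering the normalizations of the curves on $X$, we see that $(*)$ fails for $R=k$.
Let $\phi\colon C_\Omega\to X_\Omega$ be as in Proposition \ref{generic_product}.
If the closure of its image is not defined over $k'$, then spreading out $\phi$ and restricting to a general curve in the parameter space shows that $X_{k'}$ is dominated by a product of two curves.
By specialization, so is $X$.

Otherwise, let $E$ be the normalization of this curve in $X_{k'}$.
The map $C_\Omega\to E_\Omega$ is not defined over $k'$, so $E$ has genus at most one.
Since $E$ passes through the generic point of $X$, it maps nonconstantly to the abelian variety.
Thus $E$ has genus one and is isogenous to an abelian subvariety.
Abelian subvarieties are defined over $k$, and so is every elliptic curve isogenous to one defined over $k$.
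Hence $E=E_{0,k'}$ for a curve $E_0$ over $k$.
Spreading out the map $E\to X$ gives a dominant morphism $E_0\times T\to X$ for some variety $T$, and its restriction to a general curve in $T$ is still dominant.
So (3) fails in both cases.
\end{proof}

\end{document}
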